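\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\OO}{\mathrm{O}}
\newcommand{\op}[1]{\mbox{\it #1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{A Short Analysis of Pure Pairing Heaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{pure pairing heap} is a self-adjusting heap whose delete-min makes a single pairing pass. Tarjan and Xu proved that its amortized time is $\OO(\log n)$ per delete-min, $\OO(\log\log n\cdot\log\log\log n)$ per decrease-key, and $\OO(1)$ per insert or meld. We give a short, self-contained proof of their theorem. The proof also lowers the decrease-key bound to $\OO(\log\log n)$, and it applies unchanged to multipass pairing heaps. Its main step converts any labeling of the nodes that agrees with the outcomes of the links into another such labeling with exponentially smaller labels. After two conversions, a linear potential function suffices to count the links.
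\end{abstract}

\section{Introduction}\label{S:intro}

A \emph{heap} maintains a collection of items with totally ordered keys under these operations:
\begin{itemize}
\item[] $\op{make-heap}()$: Return a heap with no items.
\item[] $\op{find-min}(H)$: Report an item of $H$ whose key is minimum, if there is one.
\item[] $\op{insert}(H,v)$: Add the new item $v$ to $H$.
\item[] $\op{delete-min}(H)$: Remove the item that $\op{find-min}(H)$ reports.
\item[] $\op{meld}(H_1,H_2)$: Replace two disjoint heaps by their union.
\item[] $\op{decrease-key}(H,v,k)$: Given a pointer to $v$ in $H$, lower its key to $k$.
\end{itemize}
An arbitrary item can be deleted by a decrease-key to $-\infty$ and a delete-min.

Fibonacci heaps~\cite{FT} take $\OO(\log n)$ amortized time for delete-min and $\OO(1)$ for the other listed operations. The pairing heap~\cite{FSST} is a simpler, self-adjusting alternative that stores no balance information. This has a price. Fredman~\cite{Fredman} and Iacono and \"Ozkan~\cite{IO} showed, in two different models of self-adjusting heaps, that decrease-key needs $\Omega(\log\log n)$ amortized time if the other operations take $\OO(\log n)$. Sinnamon and Tarjan~\cite{ST} attained $\OO(\log\log n)$ for slim and smooth heaps, and $\OO(\log\log n\cdot\log\log\log n)$ for multipass pairing heaps. Tarjan and Xu~\cite{TX} introduced the pure pairing heap and proved the latter bound for it, by dividing the nodes into groups and running the multipass analysis inside each group. They left open, for both heaps, whether the factor $\log\log\log n$ is needed.

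We give a simpler proof of their main theorem~\cite[Theorem~8.2]{TX}, and the proof shows that the factor is not needed. For pure and multipass pairing heaps we obtain amortized bounds of $\OO(\log n)$ per delete-min, $\OO(\log\log n)$ per decrease-key, and $\OO(1)$ for every other operation. As in~\cite{ST,TX}, $n$ counts only the items that are in the heap at the time of the operation and are eventually deleted. The proof relies on no outside result.

The new idea is \emph{label compression}. We work with integer node labels that change rarely and predict which node wins a link. Logarithms of subtree sizes are such labels, with range $\OO(\log n)$. From any labels with range $L$ we construct labels with range $\OO(\log L)$. Roughly speaking, the number of label changes grows by a constant factor, plus $\OO(\log L)$ per decrease-key. After two compressions the range is $\OO(\log\log\log n)$, so we can afford a crude count of the links that is quadratic in the range. The pairing rule enters through just one halving lemma. We need no classification of links by pass, no reduced ranks, and no link-rank equality with its three kinds of shifts.

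Several ingredients are inherited. Temporary nodes, real links, and node sizes come from Sinnamon and Tarjan~\cite{ST}, who built on work of Iacono~\cite{Iacono}. Our anchors play the part of their masses, and our copying rule is a form of their step-up. Our once-compressed labels are a discrete counterpart of their node ranks, which descend from a potential of Pettie~\cite{Pettie}, and our final potential corresponds to their link ranks. The halving lemma generalizes the way Tarjan and Xu count links between groups. Comparing integers by their highest differing bit is familiar from radix heaps~\cite{AMOT}. Related methods have recently been used for search trees. Chmel et al.~\cite{Splay} abstract the pairing-heap analyses and apply them to splay trees. Lewenstein~\cite{Lew} proves that Greedy is $\OO(\log\log n)$-competitive by an argument that also involves shrinking blocks, boundary links, and the variation of labels.

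Sections~\ref{S:heaps} and~\ref{S:types} define the heaps and fix terminology. Section~\ref{S:fences} proves the halving lemma. Section~\ref{S:labels} introduces labels, and Section~\ref{S:compression} compresses them. Section~\ref{S:real} counts the links and proves the theorem. Section~\ref{S:remarks} contains remarks.

\section{Pure and multipass pairing heaps}\label{S:heaps}

A heap is stored as a rooted tree whose nodes are the items, with no child having a smaller key than its parent. The children of each node are kept in a list, ordered from left to right. A \emph{link} of two roots makes the one of larger key, the \emph{loser}, the leftmost child of the other, the \emph{winner}. Equal keys are resolved arbitrarily. We write $vw$ for a link with winner $v$ and loser $w$.

A find-min returns the root. A meld of two non-empty heaps links their roots, and an insertion is a meld with a new one-node heap. A decrease-key of $v$ changes the key. If $v$ is not the root, it then \emph{cuts} $v$, with its subtree, from its parent and links $v$ with the root.

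A delete-min removes the root, whose list of children becomes the \emph{root list}. If this list has any nodes, two phases follow.
\begin{itemize}
\item[] \emph{Pairing.} A \emph{pass} links the first node of the root list with the second, the third with the fourth, and so on, possibly leaving the last node unpaired. These are \emph{pairing links}. Their winners keep their places in the root list. A \emph{pure pairing heap} makes one pass. A \emph{multipass pairing heap} makes passes until one root is left.
\item[] \emph{Assembly.} A node $v$ of minimum key, found during pairing, is taken out of the root list and becomes the root of the heap. The rest of the root list is attached to the left end of the list of children of $v$.
\end{itemize}
Our analysis does not depend on the number of passes, so it covers both heaps.

Unlike~\cite{TX}, we do not call the changes of parent during assembly links. Assembly is a single catenation, and in any case it moves no more nodes than the delete-min has pairing links. With doubly linked lists, every operation takes $\OO(1)$ time plus $\OO(1)$ per pairing link.

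\section{Types of nodes and links}\label{S:types}

Fix a finite sequence of operations that starts with no heaps. We use the following terms.
\begin{itemize}
\item[] A node is \emph{temporary} if the sequence deletes it and \emph{permanent} if not.
\item[] A link $vw$ is \emph{real} if $v$ and $w$ are temporary and $w$ stays a child of $v$ until $v$ is deleted.
\item[] An \emph{external link} is a real link done by an insertion, meld, or decrease-key.
\item[] A \emph{list} is a list of children or a root list. We regard a delete-min as handing a list from one owner to the next. Thus a node enters a list only by losing a link, and it enters at the left end.
\end{itemize}

For an operation, or a link that it does, $n$ is the number of temporary nodes in the heap or heaps involved, including a temporary node being inserted or deleted. Let $\lg y=\log_2\max\{y,1\}$. Let $T$ be the number of pairing links, $R$ the number of real pairing links, $D$ the number of delete-mins, and $m$ the number of insertions and decrease-keys. Our goal is to prove $T=\OO(m+Z)$, where
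\[
Z=\sum_{\text{delete-mins}}(1+\lg n)\;+\sum_{\text{external links}}(1+\lg\lg n).
\]
All constants hidden in $\OO$ are absolute. In particular, they do not depend on the parameter $x$ used below.

\begin{lemma}\label{L:basic}
(i) Permanent nodes win at most $m$ links. (ii) A link lost by a temporary node is real or is cut by a decrease-key. (iii) If a temporary node is in a list, the last link it lost is real or has not yet been undone. In particular, if it is in a root list, that link is real.
\end{lemma}
\begin{proof}
A link $vw$ is undone only by the deletion of $v$ or by a decrease-key of $w$. If $v$ is permanent, the link is cut by a decrease-key or lasts forever. A decrease-key cuts at most one link, and a node loses at most one link that lasts forever. This gives (i). If $w$ is temporary, the link must be undone before $w$ is deleted, which gives (ii). A decrease-key that cuts $vw$ takes $w$ out of its list, and $w$ returns to a list only by losing another link. This gives (iii).
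\end{proof}

The next lemma, a time-shifting argument of the kind used in~\cite{ST,TX}, removes insertions and melds from $Z$.

\begin{lemma}\label{L:melds}
$Z\le 3\sum_{\text{\rm delete-mins}}(1+\lg n)+\sum_{\text{\rm decrease-keys}}(1+\lg\lg n)$.
\end{lemma}
\begin{proof}
Give a heap with $k$ temporary nodes potential $\lg(k!)$. The total potential is zero at the start and at the end. A delete-min lowers it by $\lg n$. A meld of heaps with $k$ and $n-k$ temporary nodes, including one done by an insertion, raises it by $\lg\binom nk\ge0$. Nothing else changes it. If the meld does a real link, then $0<k<n$, so the increase is at least $\lg n\ge(1+\lg\lg n)/2$. Hence such links contribute at most $2\sum_{\text{delete-mins}}\lg n$ to $Z$.
\end{proof}

\section{Fences}\label{S:fences}

A \emph{fence} is a marker that the analysis puts in a list. The algorithm ignores it. A fence keeps its place as nodes come and go, and it travels with its list through delete-mins. We place fences in three ways:
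\begin{itemize}
\item[] We put a fence at the left end of a list of children.
\item[] We \emph{isolate} a node in a list by putting a fence immediately on each side of it.
\item[] We \emph{enclose} a delete-min by putting a fence at each end of its root list before pairing.
\end{itemize}
A pairing link is \emph{crossing} if a fence lies between its two nodes. Each application of the following lemma uses its own set of fences.

\begin{lemma}\label{L:fences}
If $F$ fences are placed in all, then for any $x\ge2$ the enclosed delete-mins do at most $4F\lg x+6T/x$ crossing links.
\end{lemma}
\begin{proof}
If a node in the root list is isolated during a pass, isolate it at the start of that pass instead. This can only add crossing links, so we may assume that the fences in the root list do not change during a pass.

The \emph{segment} of a fence is the set of nodes between it and the next fence to its right, if there is such a fence. Nodes enter lists only at the left end, and lists are joined end to end and never split. Hence once a fence has a segment, its segment never gains a node.

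In an enclosed delete-min every node of the root list lies in a segment. Charge each crossing link to the segment of its loser. Suppose a segment has $k$ nodes at the start of a pass and is charged in that pass. All its nodes, except perhaps the first and last, are paired inside it. So it is charged at most twice in the pass, and afterward it has at most
\[
k-(k-2)/2-1=k/2
\]
nodes. Thus the segment of any one fence is charged in at most $1+\lg x\le 2\lg x$ passes with $k\le x$. These charges total at most $4F\lg x$.

A pass with $q\ge1$ links starts with at most $3q$ nodes, so at most $3q/x$ of its segments have $k>x$. Over all passes, the charges to such segments total at most $6T/x$.
\end{proof}

\begin{corollary}\label{C:isolate}
Suppose nodes are isolated $I$ times in all. For any $x\ge 2$, the number of pairing links whose winner has been isolated since it last lost a link is $\OO((I+D)\lg x+T/x)$.
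\end{corollary}
\begin{proof}
Such a winner is still alone between its two fences, so the link is crossing. Enclose every delete-min and apply Lemma~\ref{L:fences} with $F=2I+2D$.
\end{proof}

As a first application, we show that it is enough to count real links.

\begin{lemma}\label{L:real-suffice}
$T=\OO(R+m+Z)$.
\end{lemma}
\begin{proof}
Isolate each temporary node just after each link it loses. By Lemma~\ref{L:basic}(ii), $I+D\le R+m+Z$. Corollary~\ref{C:isolate}, with $x$ a large enough constant, shows that temporary nodes win at most $\OO(R+m+Z)+T/2$ pairing links. Permanent nodes win at most $m$, by Lemma~\ref{L:basic}(i).
\end{proof}

\section{Node labels}\label{S:labels}

A \emph{labeling} gives each temporary node $v$ a non-negative integer \emph{label} $v.\ell$, which is initially $0$ and changes in unit \emph{steps}. Steps may occur in the middle of an operation. A step between $t-1$ and $t$, in either direction, is a \emph{$t$-step}. We require three properties.
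\begin{itemize}
\item[] \emph{Order.} Either $v.\ell\ge w.\ell$ at the moment of every real link $vw$, or $v.\ell\le w.\ell$ at the moment of every real link $vw$. In the first case we have a \emph{max-labeling} and call larger values \emph{better}. In the second we have a \emph{min-labeling} and call smaller values better. A real link with $v.\ell=w.\ell$ is a \emph{tie}.
\item[] \emph{Range.} There is a non-decreasing, positive integer function $L$ such that the labels in a heap with $n$ temporary nodes are at most $L(n)$. During an operation, the bound is $L(n)$ for the $n$ of that operation.
\item[] \emph{Budget.} There are real numbers $p_1\ge p_2\ge\cdots\ge0$ with finite \emph{total} $P=\sum_t p_t$ such that there are at most $P$ ties and, for each $t$, at most $p_t$ $t$-steps and at most $p_t$ delete-mins with $L(n)\ge t$.
\end{itemize}
Since $L\ge1$, we have $D\le p_1\le P$. Our starting point is the following labeling.

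\begin{lemma}\label{L:sizes}
There is a max-labeling with range $L_0(n)=1+\lfloor\lg n\rfloor$ and total budget at most $Z$.
\end{lemma}
\begin{proof}
Give each temporary node $v$ a \emph{size} $v.s$, initially $1$. Just before each real link $vw$, add $w.s$ to $v.s$. A real link lasts until its winner is deleted, and meanwhile its loser wins no links. So $v.s$ counts the descendants of $v$ joined to it by paths of real links, including $v$, and $v.s\le n$.

Let $v.\ell=\lfloor\lg v.s\rfloor$. The order and range properties are immediate. Let $p_t$ be the number of delete-mins with $L_0(n)\ge t$, so that $P\le Z$. Labels never decrease, so a node makes at most one $t$-step, and if it makes one then its own deletion is counted in $p_t$. Finally, every tie $vw$ comes with a step of $v$: if the two labels had been equal before $w.s$ was added to $v.s$, the addition would have raised $v.\ell$. Hence there are at most $P$ ties.
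\end{proof}

Given any labeling, we give each temporary node $v$ an \emph{anchor} $v.a$. Roughly, it records the label of the last node to beat $v$. It starts at $0$ and changes by these rules:
\begin{itemize}
\item[] Rule 1 (dragging): If a step would make $v.\ell$ better than $v.a$, then $v.a$ makes the same step.
\item[] Rule 2 (copying): Immediately before a real link $vw$, set $w.a=v.a$.
\item[] Rule 3 (recording): Immediately after a real link $vw$, set $w.a=v.\ell$.
\item[] Rule 4 (capping): At the end of a delete-min, after all its steps, replace each anchor $a$ in the heap by $\min\{a,L(n-1)\}$.
\end{itemize}
No step of the given labeling comes between Rules 2 and 3. By induction, anchors obey the same range bound as labels, and the label of a node is never better than its anchor. Consequently,
\begin{equation}\label{E:between}
\text{at a real link $vw$, the value $v.\ell$ lies between $w.\ell$ and $w.a=v.a$,}
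\end{equation}
endpoints included. Rules 3 and 4 can therefore only shrink the interval between the label and the anchor of a node.

The next lemma says that copying seldom matters. A set $S$ of positive integers \emph{separates} integers $y$ and $z$ if $\min\{y,z\}<t\le\max\{y,z\}$ for some $t\in S$. A real link $vw$ is an \emph{$S$-mismatch} if $S$ separates $v.a$ and $w.a$ just before the copying.

\begin{lemma}\label{L:mismatch}
For any labeling, any non-empty $S$, and any $x\ge2$, the number of real pairing links that are $S$-mismatches is $\OO\bigl(\lg x\cdot\sum_{t\in S}p_t+T/x\bigr)$.
\end{lemma}
\begin{proof}
Whenever a node $v$ makes a $t$-step with $t\in S$, put a fence at the left end of its list of children, and isolate $v$ if it is in a list. Enclose every delete-min with $L(n)\ge\min S$. This uses at most $5\sum_{t\in S}p_t$ fences.

Call two integers \emph{equivalent} if $S$ does not separate them. This is an equivalence relation whose classes are intervals. Call a node in a list \emph{live} if the last link it lost is real. Regarding a real link together with its Rules 2 and 3 as one event, we claim two invariants:
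\begin{itemize}
\item[(a)] Two live nodes in the same list with no fence between them have equivalent anchors.
\item[(b)] If a live child of a temporary node $v$ has no fence to its left, its anchor is equivalent to $v.\ell$.
\end{itemize}

We check each kind of event. A $t$-step with $t\notin S$ keeps the label and the anchor of the node in their classes. After a $t$-step with $t\in S$, the new fences make both invariants vacuous wherever they mention that label or anchor. A real link $vw$ adds $w$ at the left end of the list of $v$ with anchor $v.\ell$. This preserves (b), and it preserves (a) because (b) held before. Adding a node that is not live, or removing a node, does no harm. Capping fixes all labels in the heap and maps equivalent values to equivalent values.

There remains assembly. In an enclosed delete-min, the list attached to the new root has a fence at each end, so both invariants survive. In any other delete-min, all labels and anchors in the heap are less than $\min S$. They are then all equivalent, so both invariants hold and no mismatch occurs.

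Both nodes of a real pairing link are live by Lemma~\ref{L:basic}(iii). By (a), a real pairing link that is an $S$-mismatch is a crossing link of an enclosed delete-min. Lemma~\ref{L:fences} now gives the bound.
\end{proof}

\section{Label compression}\label{S:compression}

Given a labeling and its anchors, define the \emph{level} of a temporary node $v$ by
\[
v.h=\min\bigl\{j\ge0:\ \lfloor v.\ell/2^j\rfloor=\lfloor v.a/2^j\rfloor\bigr\}.
\]
For $t\ge1$, let $S_t$ be the set of positive multiples of $2^{t-1}$. Then
\begin{equation}\label{E:level}
v.h\ge t\quad\text{if and only if}\quad S_t\text{ separates }v.\ell\text{ and }v.a.
\end{equation}
We view each change of level as a monotone run of unit steps. The steps caused by Rule~2 precede the link, and those caused by Rule~3 follow it.

\begin{lemma}\label{L:compress}
Given a labeling with range $L$ and total budget $P$, and any $x\ge2$, the levels form a min-labeling with range $L'(n)=1+\lfloor\lg L(n)\rfloor$ and budget
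\[
p'_t=C\Bigl(\frac{t}{2^t}\,(P\lg x+T/x)+e_t\Bigr).
\]
Here $e_t$ is the number of external links with $L'(n)\ge t$, and $C$ is an absolute constant.
\end{lemma}
\begin{proof}
Levels start at $0$. By~\eqref{E:between} and~\eqref{E:level}, $v.h\le w.h$ at every real link $vw$, which is the order property. The set $S_t$ can separate two integers in $[0,L(n)]$ only if $L(n)\ge2^{t-1}$, that is, only if $L'(n)\ge t$. This gives the range property.

The sequence $p'_t$ is non-increasing and has a finite sum. Since the given budget is non-increasing,
\begin{equation}\label{E:sparse}
\sum_{s\in S_t}p_s\le P/2^{t-1}.
\end{equation}
In particular, at most $p_{2^{t-1}}\le P/2^{t-1}$ delete-mins have $L'(n)\ge t$.

Next we count the upward $t$-steps of levels. Rules 3 and 4 never raise a level, and a node whose anchor is dragged stays at level $0$. So by~\eqref{E:level}, each upward $t$-step is caused by one of the following events, each of which causes at most one.
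\begin{itemize}
\item An $s$-step of a label with $s\in S_t$. There are at most $P/2^{t-1}$ of these, by~\eqref{E:sparse}.
\item The copying at an external link that is an $S_t$-mismatch. There are at most $e_t$ of these.
\item The copying at a real pairing link that is an $S_t$-mismatch. By~\eqref{E:sparse} and Lemma~\ref{L:mismatch}, with $2^tx$ in place of $x$, there are $\OO\bigl(((t+\lg x)P+T/x)/2^t\bigr)$ of these.
\end{itemize}
There are no more downward $t$-steps than upward ones, and $t+\lg x\le2t\lg x$. Hence for large enough $C$ the levels make at most $p'_t/2$ $t$-steps.

Finally we count the ties of the levels. Let $vw$ be a real link with $v.h=w.h=t$, and let $a$ be the common anchor. If $t=0$, then $v.\ell=a=w.\ell$, so $vw$ is one of the at most $P$ ties of the given labeling. If $t\ge1$, then $v.\ell$, $w.\ell$, and $a$ lie in one aligned block of $2^t$ integers, and both labels lie in the half that does not contain $a$. Rule 3 then makes $w.h$ less than $t$, so the tie comes with a $t$-step. The number of ties is thus at most $P+\sum_tp'_t/2$, which is at most $\sum_t p'_t$ for large enough $C$.
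\end{proof}

\section{Real links}\label{S:real}

Any min-labeling bounds the number of real pairing links, through a linear potential.

\begin{lemma}\label{L:count}
Given a min-labeling with range $L$ and budget $p_1,p_2,\dots$, and any $x\ge2$,
\[
R=\OO\Bigl(\lg x\cdot\sum_t t\,p_t+\sum_{\text{\rm external links}}L(n)+T/x\Bigr).
\]
\end{lemma}
\begin{proof}
Define the \emph{slack} of $v$ to be $v.\ell-v.a$. In a min-labeling it is a non-negative integer, and Rule 4 never changes an anchor.

We first count the real links whose winner has positive slack. The sum of all slacks starts at zero and is never negative. At a real link $vw$, Rule 3 lowers it by the slack of $v$. So the number of these links is at most the total increase in the sum. Steps contribute at most $P$ to this increase. The copying at a real link $vw$ contributes at most $|v.a-w.a|$. For an external link this is at most $L(n)$. For a pairing link it equals the number of $t$ for which the link is a $\{t\}$-mismatch. By Lemma~\ref{L:mismatch}, with $2^tx$ in place of $x$, the pairing links together contribute
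\[
\sum_{t\ge1}\OO\Bigl((t+\lg x)\,p_t+\frac{T}{2^tx}\Bigr)=\OO\Bigl(\lg x\cdot\sum_t t\,p_t+T/x\Bigr).
\]

Now suppose $v$ has slack zero when it wins a real pairing link. By Lemma~\ref{L:basic}(iii), the last link that $v$ lost was real. Either that link was a tie, or it left $v$ with positive slack and $v$ has made a step since. Isolate a node whenever it has just lost a tie and whenever it makes a step while in a list. This happens at most $2P$ times, and $D\le P$. By Corollary~\ref{C:isolate}, nodes of slack zero win $\OO(P\lg x+T/x)$ real pairing links. Adding the two counts and using $P\le\sum_t t\,p_t$ gives the lemma.
\end{proof}

\begin{theorem}\label{T:main}
In a pure or multipass pairing heap, a delete-min takes $\OO(1)$ time plus $\OO(1)$ per pairing link, and every other operation takes $\OO(1)$ time, in the worst case. In any sequence of operations that starts with no heaps, the total number of pairing links is $\OO(1)$ per insertion, plus $\OO(1+\lg\lg n)$ per decrease-key, plus $\OO(1+\lg n)$ per delete-min. Here $n$ is the number of temporary nodes in the heap at the time of the operation.
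\end{theorem}
\begin{proof}
The worst-case bounds were noted in Section~\ref{S:heaps}. Let $x\ge2$, to be fixed below. Apply Lemma~\ref{L:compress} to the labeling of Lemma~\ref{L:sizes}. The result has range $L_1(n)=\OO(1+\lg\lg n)$. Since $\sum_te_t=\sum_{\text{external links}}L_1(n)=\OO(Z)$, its total budget is
\[
P_1=\OO(Z\lg x+T/x).
\]
Apply Lemma~\ref{L:compress} again, to this new labeling with its own anchors. The result is a min-labeling with range $L_2(n)=1+\lfloor\lg L_1(n)\rfloor$. Since $L_2(n)^2=\OO(L_1(n))$, its budget satisfies
\[
\sum_t t\,p_t=\OO\Bigl(P_1\lg x+T/x+\sum_{\text{external links}}L_2(n)^2\Bigr)
=\OO\Bigl(Z\lg^2x+\frac{\lg x}{x}\,T\Bigr).
\]
Lemmas~\ref{L:count} and~\ref{L:real-suffice} now give
\[
T\le C'\Bigl(m+Z\lg^3x+\frac{\lg^2x}{x}\,T\Bigr)
\]
for an absolute constant $C'$. Fix a constant $x\ge2$ with $C'(\lg^2x)/x\le1/2$. Then $T=\OO(m+Z)$, and Lemma~\ref{L:melds} completes the proof.
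\end{proof}

\section{Remarks}\label{S:remarks}

One compression is enough for the bound of Tarjan and Xu. If the proof of Lemma~\ref{L:count} uses $t^2x$ instead of $2^tx$, the weight $t$ in its statement becomes $1+\lg t$. Applied to labels of range $\OO(\log\log n)$, this costs $\OO(\log\log n\cdot\log\log\log n)$ per decrease-key. The second compression makes the range so small that the weights no longer matter.

A decrease-key of a permanent node does no real link and adds nothing to $Z$. Its amortized time is therefore $\OO(1)$, as in~\cite{TX}.

The proof does not cover the standard two-pass pairing heap. There the second pass lets one node win many links in succession, and Lemma~\ref{L:fences} does not account for such links. It would be interesting to know whether label compression gives an $\OO(\log\log n)$ bound for that heap too.

\begin{thebibliography}{99}

\bibitem{AMOT}
R.~K. Ahuja, K.~Mehlhorn, J.~B. Orlin, and R.~E. Tarjan.
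Faster algorithms for the shortest path problem.
\emph{J. ACM}, 37(2):213--223, 1990.

\bibitem{Splay}
P.~Chmel, B.~Haeupler, R.~Hlad\'ik, M.~Kouck\'y, A.~Roeyskoe, V.~Rozho\v{n}, O.~Sladk\'y, and R.~E. Tarjan.
Splay trees are almost dynamically optimal.
arXiv:2607.18498, 2026.

\bibitem{Fredman}
M.~L. Fredman.
On the efficiency of pairing heaps and related data structures.
\emph{J. ACM}, 46(4):473--501, 1999.

\bibitem{FSST}
M.~L. Fredman, R.~Sedgewick, D.~D. Sleator, and R.~E. Tarjan.
The pairing heap: A new form of self-adjusting heap.
\emph{Algorithmica}, 1:111--129, 1986.

\bibitem{FT}
M.~L. Fredman and R.~E. Tarjan.
Fibonacci heaps and their uses in improved network optimization algorithms.
\emph{J. ACM}, 34(3):596--615, 1987.

\bibitem{Iacono}
J.~Iacono.
Improved upper bounds for pairing heaps.
In \emph{Proc. 7th Scandinavian Workshop on Algorithm Theory}, 2000.

\bibitem{IO}
J.~Iacono and \"O.~\"Ozkan.
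A tight lower bound for decrease-key in the pure heap model.
arXiv:1407.6665, 2014.

\bibitem{Lew}
M.~Lewenstein.
Greedy BST is $O(\log\log n)$-competitive.
arXiv:2611.35169, 2026.

\bibitem{Pettie}
S.~Pettie.
Towards a final analysis of pairing heaps.
In \emph{Proc. 46th IEEE Symposium on Foundations of Computer Science}, 2005.

\bibitem{ST}
C.~Sinnamon and R.~E. Tarjan.
Efficiency of self-adjusting heaps.
\emph{ACM Trans. Algorithms}, 2025. arXiv:2307.02772.

\bibitem{TX}
R.~E. Tarjan and X.~Xu.
Pure pairing heaps.
arXiv:2607.23118, 2026.

\end{thebibliography}

\end{document}
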